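\documentclass[11pt]{article}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{fact}[theorem]{Fact}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}

\newcommand{\C}{\mathbb{C}}
\newcommand{\M}{\mathrm{M}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fl}{\mathfrak{l}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\fc}{\mathfrak{c}}
\newcommand{\fs}{\mathfrak{s}}
\newcommand{\fr}{\mathfrak{r}}
\newcommand{\ft}{\mathfrak{t}}
\newcommand{\fz}{\mathfrak{z}}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\mrk}{mrk}
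\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\wt}{wt}

\title{Generic orbits of reductive groups\\ and the maximum rank problem for matrix spaces with symmetries}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Ivanyos, Mittal and Qiao showed that symbolic determinant identity testing (SDIT) is in deterministic polynomial time for complex matrix Lie algebras, although these can be singular while having full non-commutative rank. We extend this from Lie algebras to matrix spaces with large symmetry groups.

Our main theorem is a deterministic polynomial-time algorithm that, given any representation of a complex reductive group by its Lie algebra, finds an orbit of maximum dimension. It follows that the existence of a dense orbit, and for semisimple groups the dimension of the invariant ring, can be determined in polynomial time. For unipotent groups, finding the maximum orbit dimension is as hard as general SDIT.

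We then compute the maximum rank of a matrix space in deterministic polynomial time whenever a reductive group of its symmetries has an orbit of bounded codimension on it. We do the same whenever its symmetry group has bounded modality on the columns, on the rows, or on the space itself. This class contains the Tutte matrices of graphs, and it comes with a short certificate of maximum rank. Finally, we solve SDIT for spaces closed under iterated commutators of any one length, such as Jordan algebras and Lie triple systems. The algorithms rest on a local search over pairs consisting of a matrix and a vector in its kernel.
\end{abstract}

\section{Introduction}

\subsection{Background and motivations}

\paragraph{Matrix spaces and their ranks.}
Write $\M(\ell\times n)$ for the complex $\ell\times n$ matrices, and $\M(n)$ when $\ell=n$. A \emph{matrix space} $\cB=\langle B_1,\dots,B_m\rangle\le\M(\ell\times n)$ is given by a list of generators. For $x\in\C^m$ and $u\in\C^n$ put
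\[
B_x=\sum_i x_iB_i,\qquad \cB(u)=\{Bu: B\in\cB\}.
\]
The \emph{maximum rank problem} of Edmonds \cite{Edm67} asks for $\mrk(\cB)=\max_x\rk B_x$. For $\ell=n$, the space is \emph{singular} if $\mrk(\cB)<n$, and deciding this is \emph{symbolic determinant identity testing} (SDIT). A random $x$ solves both problems. Whether they can be solved deterministically in polynomial time is a central question of derandomization \cite{KI04}.

\paragraph{Deterministic algorithms.}
For general rational inputs, the best bound we know of is $2^{N^{o(1)}}$, where $N$ is the input length. It is derived in \cite{Goe26} from lower bounds for the permanent announced in November 2026. In polynomial time one can approximate $\mrk(\cB)$ within any constant factor larger than $1$ \cite{BJP18}. One can also compute the non-commutative rank \cite{GGOW20,IQS18}, and so detect singularity when it is caused by a \emph{shrunk subspace}, that is, a subspace that $\cB$ maps into one of smaller dimension.

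Few tractable families contain singular spaces without shrunk subspaces. The classical one consists of the spaces spanned by skew-symmetric matrices of rank two, among them the Tutte matrices of graphs \cite{Lov89}. Ivanyos, Mittal and Qiao \cite{IMQ22} added the matrix Lie algebras, and asked for a systematic approach to such spaces and to their singularity certificates. Tutte matrices and Lie algebras have a feature in common, namely a large group of symmetries. We study how far this feature alone leads.

\paragraph{Symmetries of a matrix space.}
Let $G(\cB)$ be the identity component of the algebraic group
\[
\{(A,C)\in\GL(\ell)\times\GL(n): A\cB C^{-1}=\cB\}.
\]
Its Lie algebra is $\fs(\cB)=\{(P,Q): PB-BQ\in\cB\text{ for all }B\in\cB\}$, which is found by solving a linear system. The group acts on $\cB$, on the column vectors $\C^n$ through $C$, and on the row vectors $(\C^\ell)^*$ through $A$.

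Rank is constant along orbits on $\cB$. So one matrix from a dense orbit, if there is one, has maximum rank. The obstacle is that \emph{finding a point of a dense orbit is itself a maximum rank problem}.

\paragraph{The generic orbit problem.}
Let $\fg=\langle Q_1,\dots,Q_t\rangle\le\M(n)$ be a Lie algebra. The orbit of $v\in\C^n$ under the corresponding group has dimension
\[
\dim\fg(v)=\rk\,[\,Q_1v\mid\cdots\mid Q_tv\,].
\]
The \emph{generic orbit problem} asks for a vector $v$ maximizing this number. We call $n-\max_v\dim\fg(v)$ the \emph{cohomogeneity}. Thus the action of $\fg$ gives two matrix spaces: in \cite{IMQ22} the variable is the element of $\fg$, and here it is the vector.

Generic orbits of reductive groups are a classical topic of invariant theory \cite{PV94}. They are known by classification for simple groups \cite{AVE67,Ela72}, and irreducible representations with a dense orbit are classified in \cite{SK77}. There are recursive procedures for quivers \cite{Sch92,DW02} and for tensor product actions \cite{DMW22}. We know of no earlier deterministic polynomial-time algorithm for arbitrary representations, even for deciding whether there is a dense orbit.

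\subsection{Our results}

As in \cite{IMQ22}, input matrices have entries in a number field, and time is counted in bit operations. A matrix space in $\M(n)$ is \emph{completely reducible} if $\C^n$ is a direct sum of minimal invariant subspaces. The Lie algebra of a reductive group has this property in every rational representation. Appendix~\ref{app:facts} lists the facts from Lie theory that we use.

\paragraph{Generic orbits.}
Our main theorem is the following.

\begin{theorem}\label{thm:orbit}
There is a deterministic polynomial-time algorithm that, given a completely reducible Lie algebra $\fg\le\M(n)$, finds an integer vector $v$ for which $\dim\fg(v)$ is maximum.
\end{theorem}

The algorithm does not decompose the representation and uses no classification. It answers several questions about invariants without computing any invariant.

\begin{corollary}\label{cor:inv}
Let $\fg\le\M(n)$ be a completely reducible Lie algebra, with connected group $G$ and cohomogeneity $c$. The following can be done in deterministic polynomial time.
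\begin{enumerate}
\item Compute $c$. In particular, decide whether $G$ has an open orbit.
\item Find an affine subspace of dimension $c$ on which no nonzero semi-invariant of $G$ vanishes identically. A grid of $(D+1)^c$ points in it is a hitting set for the semi-invariants of degree at most $D$.
\item For semisimple $\fg$, compute the Krull dimension of the ring of polynomial invariants, decide whether a nonconstant invariant exists, and decide whether some vector has a closed orbit and a finite stabilizer.
\end{enumerate}
\end{corollary}

\paragraph{Matrix spaces with symmetries.}
Let a connected algebraic group act linearly on $U$, and let $U_d$ be the set of points whose orbit has dimension $d$. The \emph{modality} of the action is the maximum of $\dim U_d-d$ over the nonempty $U_d$. It is zero exactly when there are finitely many orbits.

\begin{theorem}\label{thm:sym}
Given $\cB\le\M(\ell\times n)$, a matrix of maximum rank in $\cB$ can be found deterministically within each of the following time bounds.
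\begin{enumerate}
\item $(n+1)^c\,N^{O(1)}$, where $c$ is the cohomogeneity of a maximal reductive subgroup of $G(\cB)$ acting on $\cB$.
\item $N^{O(k+1)}$, where $k$ is the smallest modality among the actions of $G(\cB)$ on $\C^n$, on $(\C^\ell)^*$ and on $\cB$.
\end{enumerate}
The input consists of generators of $\cB$ only.
\end{theorem}

In part~2 the group need not be reductive. When $k$ comes from the rows or the columns, the orbits on $\cB$ may have large codimension. Both parameters are unchanged by changes of basis on either side, so the structure may be hidden.

\begin{example}\label{ex:main}
\begin{enumerate}
\item The Tutte space of a graph on $\{1,\dots,n\}$ is spanned by the matrices $E_{ab}-E_{ba}$ for its edges $ab$. It is preserved by $B\mapsto DBD$ for all invertible diagonal $D$, and these have finitely many orbits on $\C^n$. So $k=0$, and Theorem~\ref{thm:sym} includes computing the size of a maximum matching in a general graph.
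\item The maps $x\wedge(\cdot):\Lambda^p\C^{2p+1}\to\Lambda^{p+1}\C^{2p+1}$ form a space with $c=0$. Its non-commutative rank is full and nearly twice its maximum rank \cite{DM18}.
\item More generally, let $H$ be a reductive group, and let $V\to\mathrm{Hom}(U,W)$ be any equivariant linear map of $H$-modules. If $V$ has bounded cohomogeneity, or $U$ has bounded modality, then the image is tractable. Nothing is assumed about the other two modules.
\end{enumerate}
\end{example}

\paragraph{A certificate of maximum rank.}
For $u\in\C^n$ let $\fs u=\{Qu:(P,Q)\in\fs(\cB)\}$ be the tangent space to the orbit of $u$.

\begin{theorem}\label{thm:cert}
Let $\cB$ be any matrix space. If $X\in\cB$ and $u\in\ker X$ satisfy
\begin{equation}\label{eq:cert}
\dim\ker X\le\dim\fs u-\dim\cB(u),
\end{equation}
then $\rk X=\mrk(\cB)$. If $G(\cB)$ has finitely many orbits on $\C^n$, then such a pair exists and can be found in deterministic polynomial time.
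\end{theorem}

This resembles a shrunk subspace, with an orbit in place of the subspace. For a Tutte space, take the orbit under the diagonal matrices of a vector $u$ with support $S$. The orbit has dimension $|S|$. If $S$ induces $\gamma$ components and has $\nu$ neighbours outside $S$, then $\dim\cB(u)=|S|-\gamma+\nu$. The difference is $\gamma-\nu$, the expression in the Gallai--Edmonds formula.

\paragraph{Iterated commutators.}
Call $\cB\le\M(n)$ \emph{$q$-closed} if
\[
[X_1,[X_2,\dots,[X_q,Y]\cdots]]\in\cB\qquad\text{for all }X_1,\dots,X_q,Y\in\cB.
\]
The $1$-closed spaces are the matrix Lie algebras, and the $2$-closed spaces are the Lie triple systems. The latter include all Jordan algebras and Jordan triple systems of matrices, because
\[
[X,[Y,Z]]=(XYZ+ZYX)-(XZY+YZX).
\]
The degree-one part of a Lie algebra graded by $\mathbb{Z}/q$, as studied by Vinberg \cite{Vin76}, is $q$-closed in every representation.

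\begin{theorem}\label{thm:closed}
SDIT for $q$-closed spaces can be solved deterministically in time polynomial in $N$ and $q$. If the space is also completely reducible, a matrix of maximum rank can be found within the same bound.
\end{theorem}

The case $q=1$ contains the algorithmic results of \cite{IMQ22}.

\paragraph{The method and its sources.}
We keep a matrix $X\in\cB$ and a vector $u\in\ker X$, and change a few coordinates at a time. We try first to raise $\rk X$, and then to make $u$ less degenerate, as measured by the ranks of some auxiliary matrices. Suppose the sets on which these ranks are constant are smooth. Then first-order information at a local optimum gives a lower bound on the dimension of such a set, and a dimension count shows that the optimum is global. In Theorem~\ref{thm:orbit}, the kernel vector is an element of $\fg$, and the smooth sets come from the Jordan decomposition.

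Each ingredient has a history. Local search with a second objective measuring the kernel is Geelen's method for matrix completion and matching \cite{Gee99,Gee00}. A similar pair of objectives appears in Iwamasa's work on blow-ups \cite{Iwa26}. The Cartan subalgebra algorithm of \cite{GIR96}, on which \cite{IMQ22} relies, is also a search over a small grid. Counting dimensions of incidence varieties goes back to \cite{AVE67} for stabilizers and to \cite{Sch92} for quivers. Lemma~\ref{lem:jordan} is a version of the known smoothness of Jordan classes; see \cite{BK79}, and \cite{CES23} for the graded case. Our contribution is the criterion of Theorem~\ref{thm:smooth}, which turns smoothness into convergence of the search, and the algorithms derived from it.

\subsection{Open questions}

We do not give a polynomial-time algorithm for general SDIT. Section~\ref{sec:limits} shows that three natural relaxations of our hypotheses already lead to the general problem.

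Two questions seem more accessible. First, can the existence of a dense orbit be decided in polynomial time for every linear algebraic group? Second, what remains true in positive characteristic? The arguments of Section~\ref{sec:search} apply over any sufficiently large field, but the later sections use characteristic zero. In particular, the question of \cite{IMQ22} about Lie algebras in positive characteristic is not answered here.

\paragraph{The structure of the paper.}
Section~\ref{sec:search} develops the local search. Section~\ref{sec:orbit} proves Theorem~\ref{thm:orbit} and Corollary~\ref{cor:inv}. Section~\ref{sec:sym} proves Theorems~\ref{thm:sym} and~\ref{thm:cert}, and Section~\ref{sec:closed} proves Theorem~\ref{thm:closed}.

\section{Local search with a kernel vector}\label{sec:search}

Throughout this section $\cB=\langle B_1,\dots,B_m\rangle\le\M(\ell\times n)$, where the generators may be linearly dependent. Topological terms refer to the Zariski topology unless stated otherwise, and subvarieties carry their reduced structure.

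\subsection{A criterion for maximum rank}

\begin{lemma}\label{lem:criterion}
Let $X\in\cB$ and $u\in\ker X$. Let $S\subseteq\C^n$ be an irreducible locally closed set containing $u$, on which $z\mapsto\dim\cB(z)$ is constant. If
\[
\dim S\ge\dim\ker X+\dim\cB(u),
\]
then $\rk X=\mrk(\cB)$.
\end{lemma}

\begin{proof}
Let $X=B_x$, $r=\rk X$ and $\rho=\dim\cB(u)$. For $z\in S$, the linear map $y\mapsto B_yz$ has rank $\rho$. Hence
\[
Z=\{(y,z)\in\C^m\times S: B_yz=0\}
\]
is a vector bundle of rank $m-\rho$ over $S$. It is therefore irreducible, of dimension $m-\rho+\dim S\ge m+n-r$.

Choose a nonsingular $r\times r$ submatrix of $X$, with row set $I$, and let $\Delta(y)$ be the corresponding minor of $B_y$. The set
\[
Y=\{(y,z)\in\C^m\times\C^n:\Delta(y)\ne0,\ (B_yz)_i=0\text{ for all }i\in I\}
\]
is a vector bundle of rank $n-r$ over $\{\Delta\neq0\}$. So $Y$ is irreducible of dimension $m+n-r$.

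The open subset of $Z$ defined by $\Delta\ne0$ contains $(x,u)$ and is contained in $Y$. By comparing dimensions, it is dense in $Y$. Thus $B_yz=0$ holds on all of $Y$. Every $B_y$ with $\Delta(y)\ne0$ then has a kernel of dimension at least $n-r$, which gives $\mrk(\cB)\le r$.
\end{proof}

\subsection{Local optima on a grid}

A \emph{test} on $\C^s$ is a matrix whose entries are polynomials in $s$ variables. Let $\cR$ be a finite list of tests.
\begin{itemize}
\item The \emph{score} of a point $p$ is $\Phi(p)=\sum_{R\in\cR}\rk R(p)$.
\item The \emph{level set} of $p$ consists of the points at which every test has the same rank as at $p$. It is locally closed.
\item The \emph{weight} $\wt(\cR)$ is the sum, over the tests, of the number of rows times the largest degree of an entry.
\end{itemize}
The list is \emph{efficient} if its total size and weight are polynomial in $N$, and its tests can be evaluated in polynomial time. All lists used in our algorithms will visibly be efficient.

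A \emph{$j$-flat} through $p$ is the set of points that agree with $p$ outside a fixed set of at most $j$ coordinates. Fix a polynomial $\Delta$, an integer $D\ge\deg\Delta+\wt(\cR)$, and $\Omega=\{0,\dots,D\}$. A point $p\in\Omega^s$ with $\Delta(p)\ne0$ is \emph{$j$-optimal} if no $p'\in\Omega^s$ that has $\Delta(p')\ne0$ and differs from $p$ in at most $j$ coordinates has a larger score.

\begin{lemma}\label{lem:grid}
Let $p$ be $j$-optimal and let $F$ be a $j$-flat through $p$. Then $p$ has an open neighbourhood $F^\circ$ in $F$ on which $\Delta\ne0$, and which is contained in the level set of $p$.
\end{lemma}

\begin{proof}
For each test $R$, let $\rho_R$ be its maximum rank on $F$, and choose a minor of order $\rho_R$ that is not identically zero on $F$. The product of these minors and $\Delta$ is a nonzero polynomial on $F$ of degree at most $D$. It is therefore nonzero at some $p'\in F\cap\Omega^s$.

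By optimality, $\Phi(p)\ge\Phi(p')=\sum_R\rho_R$. So every test attains its maximum rank on $F$ at $p$. The set of points of $F$ where this happens and $\Delta\ne0$ is open.
\end{proof}

With $\Delta=1$, repeatedly moving to a neighbour of larger score reaches a $j$-optimal point in time $N^{O(j)}$. We call this the \emph{plain search}.

\subsection{The kernel search}

Suppose $B_x$ has rank $r$, and fix a nonsingular $r\times r$ submatrix of it, with row set $I$ and column set $J$. Let $\Delta(y)$ be this minor of $B_y$, with $\Delta=1$ if $r=0$. For $w\in\C^{n-r}$ and $\Delta(y)\neq 0$, let $\kappa(y,w)\in\C^n$ be the unique vector such that
\begin{itemize}
\item its coordinates outside $J$ form the vector $\Delta(y)w$, and
\item the coordinates of $B_y\,\kappa(y,w)$ indexed by $I$ vanish.
\end{itemize}
By Cramer's rule, $\kappa$ is a polynomial map of degree at most $n+1$. If $\Delta(y)\ne0$ and $\rk B_y=r$, then the rows in $I$ span the row space of $B_y$. In that case $w\mapsto\kappa(y,w)$ is a linear isomorphism onto $\ker B_y$.

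The \emph{kernel search} takes $\cB$, an efficient list $\cR$ of tests on $\C^n$ with score $\Phi$, and an integer $j\ge1$. It uses the grid $\Omega=\{0,\dots,D\}$ with $D=\ell+n+(n+1)\wt(\cR)$.

\begin{enumerate}
\item Set $x=0$.
\item Let $r=\rk B_x$ and choose $I,J$ as above. Set $w=0$ and $p=(x,w)$.
\item Examine all $p'=(x',w')\in\Omega^{m+n-r}$ differing from $p$ in at most $j$ coordinates.
\begin{enumerate}
\item If one of them has $\rk B_{x'}>r$, set $x=x'$ and go to Step~2.
\item Otherwise, if one of them has $\Delta(x')\ne0$ and $\Phi(\kappa(p'))>\Phi(\kappa(p))$, set $p=p'$ and repeat Step~3.
\end{enumerate}
\item With $p=(x,w)$, output $X=B_x$, $u=\kappa(p)$, and the span $E\le\C^n$ of the first partial derivatives of $\kappa$ at $p$.
\end{enumerate}

\begin{proposition}\label{prop:kernel}
The kernel search runs in time $N^{O(j)}$. Its output has the following properties.
\begin{enumerate}
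\item For every $j$-flat $F$ through $p$, there is an open neighbourhood $F^\circ$ of $p$ in $F$ such that, for all $p'=(x',w')\in F^\circ$, the vector $\kappa(p')$ lies in $\ker B_{x'}$ and in the level set of $u$.
\item $\dim E\ge\dim\ker X+\dim\cB(u)$.
\end{enumerate}
\end{proposition}

\begin{proof}
Move (a) occurs at most $n$ times. Move (b) preserves the rank $r$ and raises the score, so it occurs polynomially often between two moves (a). Step~3 examines $N^{O(j)}$ points. Their coordinates lie in $\Omega$, so all numbers have polynomial length.

When the search stops, $p$ is $j$-optimal for $\Delta$ and the list consisting of $B_x$ and the tests $R\circ\kappa$ for $R\in\cR$. Part~1 follows from Lemma~\ref{lem:grid}.

The partial derivatives of $\kappa$ with respect to $w$ span $\ker X$, so $\ker X\subseteq E$. By part~1, the identity $B_{x'}\kappa(p')=0$ holds on the line through $p$ in the direction of $x_i$. Differentiating it gives
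\[
B_iu+X\,\frac{\partial\kappa}{\partial x_i}(p)=0 .
\]
Hence $\cB(u)\subseteq X(E)$, and $\dim E=\dim\ker X+\dim X(E)\ge\dim\ker X+\dim\cB(u)$.
\end{proof}

\begin{theorem}\label{thm:smooth}
Let $\cR$ be an efficient list of tests on $\C^n$. Suppose that each of its level sets is smooth, and that $z\mapsto\dim\cB(z)$ is constant on each of them. Then the kernel search with $j=1$ finds a matrix of maximum rank in $\cB$ in polynomial time.
\end{theorem}

\begin{proof}
Let $S$ be the irreducible component through $u$ of the level set of $u$. It is unique by smoothness. By Proposition~\ref{prop:kernel}(1), $\kappa$ maps a neighbourhood of $p$ in each coordinate line into $S$. So $E$ lies in the tangent space $T_uS$. Using smoothness and Proposition~\ref{prop:kernel}(2),
\[
\dim S=\dim T_uS\ge\dim E\ge\dim\ker X+\dim\cB(u).
\]
Now apply Lemma~\ref{lem:criterion}.
\end{proof}

\begin{example}
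Let $B_i=a_ib_i^{T}$ have rank one, and take the $1\times1$ tests $b_i^{T}z$. Each level set is open in a linear subspace, and on it $\cB(z)=\langle a_i:b_i^Tz\ne0\rangle$ is constant. This recovers a polynomial-time algorithm for linear matroid intersection, close to that of \cite{Gee99}.
\end{example}

\section{Generic orbits of reductive Lie algebras}\label{sec:orbit}

\subsection{Four tests with smooth level sets}

Let $\fg\le\M(n)$ be a completely reducible Lie algebra of dimension $t$. The \emph{Jordan tests} on $\fg$ are the four matrices
\[
(\ad\xi)^t,\qquad \xi^n,\qquad \ad\xi,\qquad \xi ,
\]
viewed as functions of $\xi\in\fg$. Here $\ad\xi$ acts on $\fg$. Given a basis of $\fg$, they form an efficient list.

\begin{lemma}\label{lem:jordan}
Every level set of the Jordan tests is smooth.
\end{lemma}

\begin{proof}
Fix $\xi\in\fg$, with level set $\Sigma$ and Jordan decomposition $\xi=s+\nu$, where $s$ is diagonalizable and $\nu$ is nilpotent. Let $\fl$ be the centralizer of $s$ in $\fg$. By Fact~\ref{fact:red}, $\fl=\fc\oplus\fl'$, where $\fl'$ is semisimple and the centre $\fc$ consists of diagonalizable matrices. Moreover $s\in\fc$ and $\nu\in\fl'$.

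Put $\fm=[s,\fg]$, $V_0=\ker s$ and $V_1=s\,\C^n$. The decompositions
\[
\fg=\fl\oplus\fm,\qquad \C^n=V_0\oplus V_1
\]
are preserved by $\fl$. Let $\fl^\circ$ be the open set of elements of $\fl$ that act invertibly on $\fm$ and on $V_1$. It contains $\xi$.

\emph{The level set inside $\fl$.}
Let $\eta=h+\mu\in\fl^\circ$, with $h\in\fc$ and $\mu\in\fl'$. The ranks of the four tests at $\eta$ are
\begin{align*}
&\dim\fm+\rk(\ad_{\fl'}\mu)^t, &&\dim V_1+\rk(\eta|_{V_0})^n,\\
&\dim\fm+\rk\ad_{\fl'}\mu, &&\dim V_1+\rk\eta|_{V_0}.
\end{align*}
At $\xi$, the first two equal $\dim\fm$ and $\dim V_1$. We compare $\eta$ with $\xi$ one test at a time.

The first rank agrees exactly when $\mu$ is nilpotent. Assume this. Since $h$ is diagonalizable and commutes with $\mu$, the second rank agrees exactly when $h$ belongs to the subspace
\[
\fc_0=\{h\in\fc: h|_{V_0}=0\}.
\]

Let $L'$ be the connected group of $\fl'$, and let $\cO$ be the $L'$-orbit of $\nu$. The third rank agrees exactly when the orbit of $\mu$ has the same dimension as $\cO$. By Fact~\ref{fact:nil}, only finitely many other nilpotent orbits have this dimension, and none of them has $\nu$ in its closure. Shrink $\fl^\circ$ by removing the elements whose $\fl'$-component lies in one of these closures. Then the third rank agrees exactly when $\mu\in\cO$.

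If $h\in\fc_0$ and $\mu\in\cO$, then $\eta|_{V_0}=\mu|_{V_0}$ is conjugate to $\nu|_{V_0}=\xi|_{V_0}$. So the fourth rank agrees as well. We conclude that
\[
\Sigma\cap\fl^\circ=(\fc_0+\cO)\cap\fl^\circ .
\]
This is open in $\fc_0\times\cO$, and hence smooth.

\emph{From $\fl$ to $\fg$.}
Let $G'$ be the connected group of $[\fg,\fg]$. Consider
\[
\varphi:G'\times\fl^\circ\to\fg,\qquad(\gamma,\eta)\mapsto\gamma\eta\gamma^{-1}.
\]
The image of its differential at $(1,\xi)$ is $[\fg,\xi]+\fl$. This is all of $\fg$, because $\ad\xi$ is invertible on $\fm$. So $\varphi$ is a submersion there.

The ranks of the tests are invariant under $G'$. Hence $\varphi^{-1}(\Sigma)=G'\times(\Sigma\cap\fl^\circ)$, which is smooth. In local analytic coordinates a submersion is a projection, so $\Sigma$ is smooth at $\xi$.
\end{proof}

\subsection{The algorithm}

\begin{proof}[Proof of Theorem~\ref{thm:orbit}]
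Let $Q_1,\dots,Q_t$ be a basis of $\fg$. Let $\cB\le\M(n\times t)$ consist of the matrices
\[
B_v=[\,Q_1v\mid\cdots\mid Q_tv\,],\qquad v\in\C^n,
\]
so that $\rk B_v=\dim\fg(v)$. Identify $\C^t$ with $\fg$. Then $B_v\xi=\xi v$, so $\ker B_v$ is the stabilizer of $v$ in $\fg$, and $\cB(\xi)$ is the image of the matrix $\xi$.

In particular, $\dim\cB(\xi)=\rk\xi$ is constant on the level sets of the Jordan tests. These level sets are smooth by Lemma~\ref{lem:jordan}. By Theorem~\ref{thm:smooth}, the kernel search with the Jordan tests and $j=1$ finds the required $v$.
\end{proof}

\subsection{Slices and invariants}

\begin{lemma}\label{lem:slice}
Let $\fg\le\M(n)$ be a Lie algebra with connected group $G$, let $v\in\C^n$, and let $W$ be a linear complement of $\fg(v)$. Then $G\cdot(v+W)$ is dense in $\C^n$.
\end{lemma}

\begin{proof}
The map $(\gamma,w)\mapsto\gamma(v+w)$ has surjective differential at $(1,0)$. So its image contains a nonempty Euclidean open set.
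\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:inv}]
Let $v$ be the output of Theorem~\ref{thm:orbit}. Then $c=n-\dim\fg(v)$, which proves part~1.

Choose a complement $W$ of $\fg(v)$ spanned by $c$ standard basis vectors. The zero set of a semi-invariant is $G$-stable. By Lemma~\ref{lem:slice}, a semi-invariant that vanishes on $v+W$ is zero. This proves part~2.

Part~3 follows from part~1 and Fact~\ref{fact:inv}.
\end{proof}

\section{Matrix spaces with symmetries}\label{sec:sym}

In this section $B_1,\dots,B_m$ is a basis of $\cB$. We write $G=G(\cB)$ and $\fs=\fs(\cB)$, and we let $(P_1,Q_1),\dots,(P_t,Q_t)$ be a basis of $\fs$.

\subsection{Small cohomogeneity}

\begin{proof}[Proof of Theorem~\ref{thm:sym}(1)]
Compute the Lie algebra $\fr$ of a maximal reductive subgroup of $G$, as in Appendix~\ref{app:levi}. It acts on $\cB$ by $(P,Q)\cdot B=PB-BQ$, and this action is completely reducible.

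Theorem~\ref{thm:orbit} gives $X\in\cB$ such that $\fr\cdot X$ has codimension $c$ in $\cB$. Choose $c$ of the $B_i$ spanning a complement $W$. By Lemma~\ref{lem:slice}, the union of the orbits through $X+W$ is dense, so it contains a matrix of maximum rank. Rank is constant on orbits, so $X+W$ contains such a matrix too.

The minors have degree at most $n$ on $X+W$. It therefore suffices to try the $(n+1)^c$ points whose coordinates in $W$ lie in $\{0,\dots,n\}$.
\end{proof}

\subsection{Small modality}

For $(A,C)\in G$ we have $\cB(Cz)=A\,\cB(z)$. So $\dim\cB(z)$ is constant on the $G$-orbits in $\C^n$. We use the two tests
\[
[\,B_1z\mid\cdots\mid B_mz\,]\qquad\text{and}\qquad[\,Q_1z\mid\cdots\mid Q_tz\,],
\]
whose ranks are $\dim\cB(z)$ and $\dim\fs z$. Their level sets are $G$-stable. They need not be smooth, but the group supplies large subvarieties of them.

\begin{lemma}\label{lem:family}
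Let $(X,u,E)$ be the output of the kernel search with these two tests and parameter $j$. Put $d=\dim\fs u$ and $e=\dim(E+\fs u)-d$. Then the level set of $u$ contains an irreducible locally closed set $S$ with $u\in S$ and
\[
\dim S\ge d+\min(e,j).
\]
\end{lemma}

\begin{proof}
Let $p$ be the final point of the search. Choose $\min(e,j)$ coordinates such that the corresponding partial derivatives of $\kappa$ at $p$ are linearly independent modulo $\fs u$. Let $F$ be the flat through $p$ in these coordinates, and let $F^\circ$ be as in Proposition~\ref{prop:kernel}.

The image of the morphism
\[
G\times F^\circ\to\C^n,\qquad(\gamma,p')\mapsto\gamma\,\kappa(p'),
\]
contains $u$ and lies in the level set of $u$. The differential at $(1,p)$ has rank $d+\min(e,j)$. So the closure of the image is irreducible and has at least this dimension. Let $S$ be the intersection of this closure with the level set. It is locally closed and dense in the closure, as required.
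\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:sym}(2)]
We give one algorithm for each of the three actions. Each is correct on all inputs, so we can interleave them and stop when one finishes.

\emph{Columns.}
For $j=1,2,\dots$, run the kernel search and compute $d$ and $e$ as in Lemma~\ref{lem:family}. Stop and return $X$ as soon as $e\le j$. At that point
\[
\dim S\ge d+e\ge\dim E\ge\dim\ker X+\dim\cB(u),
\]
so $X$ has maximum rank by Lemma~\ref{lem:criterion}.

If instead $e>j$, then $S$ has dimension at least $d+j$, and all its points have orbits of dimension $d$. So the modality on $\C^n$ is at least $j$. If this modality is $k$, the algorithm therefore stops with $j\le k+1$.

\emph{Rows.}
Apply the same algorithm to the transposed space.

\emph{The space itself.}
For $j=1,2,\dots$, run the plain search on $x\in\C^m$ with two tests: the matrix $B_x$, and the matrix whose columns are the vectorizations of $P_iB_x-B_xQ_i$. Let $d$ be the dimension of the orbit of $B_x$ at the final point, and let $e=m-d$.

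Choose $\min(e,j)$ coordinate directions that are independent modulo the tangent space of this orbit. As in Lemma~\ref{lem:family}, and using Lemma~\ref{lem:grid}, the level set of $x$ has dimension at least $d+\min(e,j)$. If $e\le j$, the level set is dense in $\C^m$, so $B_x$ has maximum rank and we stop. Otherwise the modality on $\cB$ is at least $j$, and the time bound follows as before.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:cert}]
The first statement is Lemma~\ref{lem:criterion} with $S=G\cdot u$, which has dimension $\dim\fs u$.

Suppose that $G$ has finitely many orbits on $\C^n$, and run the kernel search with $j=1$. The level set of $u$ is a finite union of orbits of dimension $d$, so Lemma~\ref{lem:family} forces $e=0$. Thus $E\subseteq\fs u$, and Proposition~\ref{prop:kernel}(2) gives \eqref{eq:cert}.
\end{proof}

\section{Spaces closed under iterated commutators}\label{sec:closed}

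\begin{proof}[Proof of Theorem~\ref{thm:closed}]
Let $B_1,\dots,B_m$ be a basis of the $q$-closed space $\cB$.

\emph{The completely reducible case.}
Let $\omega=e^{2\pi i/q}$, let $\Pi$ be the cyclic shift matrix of size $q$, and let $\Lambda$ be a diagonal matrix with $\Lambda\Pi\Lambda^{-1}=\omega\Pi$. Put
\[
\widetilde\cB=\{B\otimes\Pi:B\in\cB\}\le\M(nq),
\]
and let $\fg$ be the Lie algebra generated by $\widetilde\cB$. A basis of $\fg$, consisting of iterated commutators of the $B_i\otimes\Pi$, can be found in time polynomial in $N$ and $q$.

Diagonalizing $\Pi$ splits $\C^{nq}$ into $q$ copies of $\C^n$, on which $B\otimes\Pi$ acts as $\omega^aB$ for $a=0,\dots,q-1$. Each copy has the same invariant subspaces as $\cB$. So $\fg$ is completely reducible.

Let $\theta$ be conjugation by $I\otimes\Lambda$. The algebra $\fg$ is spanned by the right-normed commutators of elements of $\widetilde\cB$. Such a commutator of length $a$ has the form $Y\otimes\Pi^a$, and $\theta$ multiplies it by $\omega^a$. If $a\equiv1\pmod q$, then $Y\in\cB$, by repeated use of $q$-closedness. Hence $\widetilde\cB$ is exactly the fixed space in $\fg$ of the linear map $\tau=\omega^{-1}\theta$.

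The map $\tau$ has finite order and preserves each level set $\Sigma$ of the Jordan tests on $\fg$. By Lemma~\ref{lem:jordan} and Fact~\ref{fact:fix}, its fixed locus $\Sigma\cap\widetilde\cB$ is smooth.

Run the plain search on $x\in\C^m$ with $j=1$, using the Jordan tests of $B_x\otimes\Pi$. By Lemma~\ref{lem:grid}, the level set of the final point $x$ contains a neighbourhood of $x$ in every coordinate line. Its tangent space at $x$ is therefore $\C^m$. Being smooth, the level set has dimension $m$, so it is dense. The rank of $B_y\otimes\Pi$, which equals $q\rk B_y$, is constant on it. Thus $\rk B_x=\mrk(\cB)$.

\emph{The general case.}
Compute the unital associative algebra $\cA$ generated by $\cB$. In characteristic zero its radical is
\[
\mathcal{J}=\{a\in\cA:\operatorname{tr}(ab)=0\text{ for all }b\in\cA\},
\]
which is found by linear algebra. Let $\lambda(a)$ denote left multiplication by $a$ on $\cA/\mathcal{J}$.

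Since $\lambda$ is an algebra homomorphism, $\lambda(\cB)$ is $q$-closed. It is completely reducible, because its invariant subspaces are the left ideals of the semisimple algebra $\cA/\mathcal{J}$. A matrix $a\in\cA$ is nonsingular exactly when it is a unit of $\cA$, which holds exactly when $\lambda(a)$ is nonsingular. So SDIT for $\cB$ is solved by applying the first case to $\lambda(\cB)$.
\end{proof}

\section{Limits of the hypotheses}\label{sec:limits}

\begin{proposition}
General SDIT reduces in polynomial time to each of the following problems.
\begin{enumerate}
\item Computing $\max_v\dim\fg(v)$ for an abelian Lie algebra $\fg$ of nilpotent matrices.
\item SDIT for spaces whose symmetry group has a dense orbit on the column vectors and a dense orbit on the row vectors.
\item The maximum rank problem for $1$-closed spaces that are not required to be completely reducible.
\end{enumerate}
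\end{proposition}

\begin{proof}
Let $\cB=\langle B_1,\dots,B_m\rangle\le\M(n)$ be arbitrary.

For part~1, let $u\in\C^n$ act on $\C^m\oplus\C^n$ by $(x,y)\mapsto(0,B_xu)$. The product of any two of these operators is zero. They form a Lie algebra $\fg$ with $\dim\fg((x,y))=\rk B_x$.

For part~2, take the space of all matrices
\[
\begin{pmatrix}*&*&*\\0&B&*\\0&0&*\end{pmatrix}\in\M(n+2),\qquad B\in\cB,
\]
where the starred entries are arbitrary. It is singular exactly when $\cB$ is. Scaling the last column and adding other columns to it preserves the space. These symmetries act transitively on the column vectors with nonzero last coordinate. The same argument applies to the first row.

For part~3, take the matrices $\left(\begin{smallmatrix}0&B\\0&0\end{smallmatrix}\right)$ with $B\in\cB$. This kind of obstruction is also noted in \cite{IMQ22}.
\end{proof}

\appendix

\section{Facts about Lie algebras and group actions}\label{app:facts}

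The first two facts are standard; see \cite{Jac62,CM93}.

\begin{fact}\label{fact:red}
A Lie algebra $\fg\le\M(n)$ is completely reducible exactly when it is the direct sum of its centre and a semisimple ideal, and its centre consists of diagonalizable matrices. In that case $\fg$ contains the diagonalizable and nilpotent parts of its elements, and its nilpotent matrices lie in $[\fg,\fg]$. The centralizer in $\fg$ of a diagonalizable element of $\fg$ is again completely reducible.
\end{fact}

\begin{fact}\label{fact:nil}
A semisimple Lie algebra $\fl'\le\M(n)$ is the Lie algebra of a connected algebraic group $L'\le\GL(n)$. An element $\mu\in\fl'$ is a nilpotent matrix exactly when $\ad_{\fl'}\mu$ is nilpotent. The nilpotent elements form finitely many $L'$-orbits. The orbit of $\mu$ is smooth and locally closed, it has dimension $\rk\ad_{\fl'}\mu$, and its boundary consists of orbits of smaller dimension.
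\end{fact}

\begin{fact}\label{fact:fix}
The fixed locus of an automorphism of finite order of a smooth complex variety is smooth.
\end{fact}

This holds because such an automorphism is linear in suitable analytic coordinates around each fixed point.

\begin{fact}[{\cite{PV94,Pop70}}]\label{fact:inv}
Let $G\le\GL(n)$ be connected and semisimple, with cohomogeneity $c$ on $\C^n$. Then its ring of polynomial invariants has Krull dimension $c$. If some vector has a finite stabilizer, then a generic vector has a finite stabilizer and a closed orbit.
\end{fact}

The first statement combines Rosenlicht's theorem with the fact that rational invariants of a semisimple group are quotients of polynomial invariants. The second is a case of Popov's stability criterion.

\section{Computing a maximal reductive subalgebra}\label{app:levi}

Let $\fs$ be the Lie algebra of a connected linear algebraic group $G$, given by a basis. We perform three steps.
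\begin{enumerate}
\item Compute the solvable radical of $\fs$ and a Levi subalgebra $\fl$ \cite{GIKR97}.
\item Compute the centralizer $\fz$ of $\fl$ in the radical, and a Cartan subalgebra of $\fz$ \cite{GIR96}.
\item Let $\ft$ be the span of the diagonalizable parts of a basis of this Cartan subalgebra \cite{BBCIL96}. Output $\fr=\fl\oplus\ft$.
\end{enumerate}
The cited algorithms are deterministic and run in polynomial time. The one in \cite{GIKR97} is stated over $\mathbb{Q}$. For a number field $K$ we apply it after restricting scalars. Its output is a $K$-subspace, since by Malcev's theorem it is conjugate to a Levi subalgebra over $K$ under inner automorphisms, which are $K$-linear.

To see that the output is correct, recall that every connected reductive subgroup of $G$ lies in a maximal one, and that the maximal ones are conjugate \cite{Mos56}. So some maximal reductive subgroup has Lie algebra $\fl\oplus\ft_0$, where $\ft_0$ is a maximal torus of the radical and is contained in $\fz$.

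The Cartan subalgebras of the algebraic Lie algebra $\fz$ are the centralizers of its maximal tori. On such a subalgebra, taking diagonalizable parts is the linear projection onto the torus. Thus $\ft$ is a maximal torus of $\fz$. It is conjugate to $\ft_0$ under the group of $\fz$, which centralizes $\fl$. Hence $\fr$ is conjugate to $\fl\oplus\ft_0$.

\end{document}
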